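\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\Fix}{\mathrm{Fix}}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}[section]

\title{Systolic and entropy inequalities for Anosov Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The shortest period of an Anosov Reeb flow on a closed three-manifold is at most a universal constant times the square root of the contact volume. No symmetry, convexity or Finsler structure is assumed, and the constant does not depend on the manifold. Moreover, the topological entropy of these flows cannot collapse: its square times the contact volume is bounded from below by a universal positive constant, and by a universal multiple of the simplicial volume. Both inequalities are known to fail for general Reeb flows.
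\end{abstract}

\section*{Introduction}

Let $\alpha$ be a contact form on a closed connected three-manifold $M$. Write $T_{\min}(\alpha)$ for the shortest period of a closed orbit of its Reeb flow and $\vol(M,\alpha)$ for the integral of $\alpha\wedge d\alpha$. The systolic ratio of $\alpha$ is
\[
\rho_{\rm sys}(M,\alpha):=\frac{T_{\min}(\alpha)^2}{\vol(M,\alpha)}.
\]
For the geodesic flow of a Riemannian surface, $T_{\min}$ is the length of a shortest closed geodesic and the volume is $2\pi$ times the area. The inequalities of Hebda \cite{heb82}, Gromov \cite{gro83} and Croke \cite{cro88} thus bound $\rho_{\rm sys}$ on this class of contact forms. The study of such inequalities from the contact point of view was proposed by \'Alvarez Paiva and Balacheff \cite{apb14}.

Abbondandolo, Bramham, Hryniewicz and Salom\~ao discovered that there is no general bound: every contact structure on a closed three-manifold is defined by forms of arbitrarily large systolic ratio \cite{abhs18,abhs19}. This raises the question of which properties of a Reeb flow do force a systolic inequality. One has an inequality near Zoll forms \cite{abhs18,ab23}, on convex hypersurfaces \cite{vit00} and for Finsler metrics on essential manifolds \cite{apbt16}. Circle symmetry gives further classes. Spheres of revolution satisfy the sharp bound $\rho_{\rm sys}\leq 1/2$, as shown in \cite{abhs21}, and Vialaret \cite{via} has treated invariant contact forms on Seifert bundles with non-zero Euler number. On the other hand, Geiges, Hedicke and Sa\u{g}lam \cite{ghs26} have shown that Bott integrability is not enough. Each of the global results in this list uses a geometric structure or a symmetry in addition to the flow. The purely dynamical condition considered in \cite{abhs18b}, dynamical convexity, is not known to suffice on the three-sphere.

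Our first result says that hyperbolicity suffices, with the same constant for all manifolds.

\begin{mainthm}\label{thm1}
There is a number $C$ such that every contact form $\alpha$ with Anosov Reeb flow on a closed connected three-manifold $M$ satisfies
\[
T_{\min}(\alpha)^2\leq C\,\vol(M,\alpha).
\]
\end{mainthm}

The hypothesis is an open condition on $\alpha$ and involves only the dynamics. It covers far more than geodesic flows. Foulon and Hasselblatt \cite{fh13} have constructed Anosov Reeb flows on hyperbolic three-manifolds, and by a theorem of Marty \cite{mar23} every skew $\R$-covered Anosov flow is orbit equivalent to a Reeb flow. To our knowledge, the inequality is new even if $C$ is allowed to depend on $M$. The closest earlier result that we know of concerns mean actions of closed orbits of Anosov Reeb flows and is due to Bechara Senior, Hryniewicz and Salom\~ao \cite{bhs20}.

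The picture for the topological entropy $h_{\rm top}$ is similar. For Riemannian metrics, the normalized entropy is bounded from below in terms of the Euler characteristic of a surface, by Katok \cite{kat82}, and in terms of the simplicial volume $\|\cdot\|$, by Gromov \cite{gro82}. Abbondandolo, Alves, Sa\u{g}lam and Schlenk \cite{aass23} proved that such bounds survive for Finsler metrics, but that every closed contact manifold has Reeb flows of unit volume and arbitrarily small entropy. Our second result rules out this collapse for Anosov flows.

\begin{mainthm}\label{thm2}
There is a number $c>0$ such that every contact form $\alpha$ with Anosov Reeb flow on a closed connected three-manifold $M$ satisfies
\[
h_{\rm top}(\alpha)^2\,\vol(M,\alpha)\geq c\,\max\{1,\|M\|\}.
\]
\end{mainthm}

If $M$ is hyperbolic, the contact volume normalized by the entropy is therefore at least a universal multiple of the hyperbolic volume. Passing to finite covers shows that the linear dependence on $\|M\|$ cannot be improved. For suspensions of pseudo-Anosov maps, an inequality in the same spirit is due to Kojima and McShane \cite{km18}.

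We do not determine the best constants. Those produced by our proofs are not explicit, because we use the theorem of Breuillard, Green and Tao on approximate groups \cite{bgt12}. Our arguments need the invariant foliations of an Anosov flow and do not apply to dynamically convex forms.

\medskip

Here is an outline of the proofs. The orbits of the lifted flow on the universal cover form a strip, in which the stable and unstable leaves are the vertical and horizontal lines and $d\alpha$ defines an area. A shortest closed orbit, of period $T$, determines an immersed annulus transverse to the flow, whose area $\ell$ is the sum of $T$ and the period of the other boundary orbit. This annulus has the role played in \cite{abhs21} by the Birkhoff annulus of a minimal equator. It would be enough to show that orbits need time $T^2/\ell$ to return to it. A return is described by a deck transformation, which moves a certain interval either to a nested position or to a crossing one. Nested returns do take time at least $T^2/\ell$; this is a version of Hebda's collar argument for a shortest geodesic.

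Crossing returns can be quick. We divide the annulus into cells, which record how much an orbit twists around the closed orbit. A crossing return from a cell to itself would let us cut and paste two copies of the closed orbit and obtain a shorter one. This proves Theorem \ref{thm1} if some cell carries a definite fraction of the area. If no cell does, the area form is nearly a product on a large rectangle, and a Margulis lemma excludes quick crossing returns to a band of definite area.

For Theorem \ref{thm2} we use rectangles of area comparable to $1/h_{\rm top}$. The Margulis measures have bounded distortion on them, so both the Margulis lemma and Besicovitch's covering argument apply. The former gives the uniform bound and the latter the bound by $\|M\|$.

\section{The orbit space of an Anosov Reeb flow}

Let $\alpha$ be as in the theorems. After passing to a cover of degree at most two, we assume that the stable and unstable bundles are orientable. This costs at most a factor $2$ in the constants. All constants, including those implied by $O(\cdot)$, are universal.

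Let $\Gamma=\pi_1(M)$, let $\phi^s$ be the lifted flow on the universal cover $\wM$, and let $\pi:\wM\to\Or$ be the projection onto its space of orbits. It is known that $\Or$ is a plane, that $\wM\cong\R^3$, and hence that $\Gamma$ is torsion free. Barbot \cite{bar01} proved that the flow is skew $\R$-covered. We use the following description of such flows, due to Barbot \cite{bar95} and Fenley \cite{fen94}; see also \cite[Section 2.1]{bm24}.

\begin{enumerate}
\item[(A1)] There is an identification $\Or=\{(x,y)\in\R^2\mid x<y<x+1\}$ in which the weak stable leaves are the lines $x=\mathrm{const}$ and the weak unstable leaves are the lines $y=\mathrm{const}$. The group $\Gamma$ acts on $\R$ by increasing homeomorphisms which commute with $x\mapsto x+1$, and it acts diagonally on $\Or$.
\item[(A2)] The stabilizer of a point of $\R$ is trivial or infinite cyclic. If $g\neq 1$ has a fixed point in $\R$, then it has exactly two in $[0,1)$, one attracting and one repelling. We call such a $g$ {\em hyperbolic}.
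\item[(A3)] If a hyperbolic $g$ fixes $x$, then the weak stable leaf $x$ contains exactly one $g$-invariant orbit. On it $g$ acts as $\phi^{\per(g,x)}$, where $|\per(g,x)|\geq T_{\min}$, and $\per(g,x)>0$ if and only if $x$ is attracting. Every closed orbit arises in this way, and the fixed points of hyperbolic elements are dense in $\R$.
\end{enumerate}

By (A2), two hyperbolic elements with a common fixed point have a common non-trivial power, and so they have the same fixed set. Also, if $x<x'$, $gx>x$ and $gx'<x'$, then $g$ has an attracting fixed point in $(x,x')$.

We write $\pi(q)=(x(q),y(q))$. A {\em rectangle} is a product of two compact intervals which is contained in $\Or$. The form $d\alpha$ induces a $\Gamma$-invariant area measure $\omega$ on $\Or$, and the contact volume on $\wM$ is the product of $\omega$ and the time along orbits.

Let $b$ be a strong unstable leaf in $\wM$, lying over the line $y$. If $x(q)\in(y-1,y)$, there is a unique number $\theta_b(q)$ such that the strong stable leaf of $\phi^{-\theta_b(q)}(q)$ meets $b$. Clearly
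\[
\theta_b\circ\phi^s=\theta_b+s,\qquad \theta_{\phi^s b}=\theta_b-s,\qquad \theta_{gb}(gq)=\theta_b(q).
\]
For two such leaves $b,b'$, the difference $\theta_b(q)-\theta_{b'}(q)$ depends only on $x(q)$. We denote it by $F_{b,b'}(x)$. Then $F_{b,b''}=F_{b,b'}+F_{b',b''}$ and $F_{gb,gb'}(gx)=F_{b,b'}(x)$. The second part of the next lemma is the familiar relation between cross ratios and symplectic area, see \cite{ota92}.

\begin{lem}\label{basic}
{\rm (i)} If a hyperbolic $g$ fixes $x$, then $F_{b,gb}(x)=\per(g,x)$ for every $b$ which meets the weak stable leaf $x$.

{\rm (ii)} If $[x,x']\times[y,y']$ is a rectangle and $b,b'$ lie over $y,y'$ respectively, then
\[
F_{b,b'}(x')-F_{b,b'}(x)=-\,\omega\bigl([x,x']\times[y,y']\bigr).
\]
\end{lem}

\begin{proof}
Each strong stable leaf inside the weak leaf $x$ meets the invariant orbit, so $g$ acts on the set of these leaves as $\phi^{\per(g,x)}$. This gives (i).

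The strong leaves are tangent to $\ker\alpha$. Hence the left-hand side in (ii) is the holonomy of the connection $\alpha$ around the rectangle. By Stokes' theorem, (ii) holds up to a sign which is the same for all rectangles. To find the sign, take a hyperbolic $\gamma$, an attracting fixed point $u$, and the fixed point $v\in(u,u+1)$. Put $T=\per(\gamma,u)>0$ and $\bar T=-\per(\gamma,v)>0$. The orbits $(u,v)$ and $(v,u+1)$ are $\gamma$-invariant. So if $b$ lies over $v$ and $\bar b$ lies over $u+1$, then
\begin{equation}\label{leaves}
\gamma b=\phi^{T}b,\qquad \gamma\bar b=\phi^{-\bar T}\bar b.
\end{equation}
The monotone function $\sigma:=F_{\bar b,b}$ on $(u,v)$ therefore satisfies
\begin{equation}\label{sigma}
\sigma(\gamma x)=\sigma(x)-T-\bar T.
\end{equation}
Since $\gamma x<x$ on $(u,v)$, the function $\sigma$ is increasing. This is the asserted sign.
\end{proof}

\begin{lem}\label{nil}
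If $g$ is hyperbolic and $g,k$ generate a virtually nilpotent group, then $k$ preserves $\Fix(g)\subset\R$.
\end{lem}

\begin{proof}
Otherwise $g$ and $kgk^{-1}$ have disjoint fixed sets. Both act on $\R/\Z$ with north-south dynamics, so high powers of them generate a free group of rank two.
\end{proof}

\section{The collar of a shortest closed orbit}\label{collar}

From now on $\gamma,u,v,T,\bar T,b,\bar b,\sigma$ are as in the proof of Lemma \ref{basic}, for a closed orbit of period $T=T_{\min}$. Then $\gamma$ generates the stabilizer of $u$, which is also that of $v$. Set
\[
\ell:=T+\bar T,\qquad \tau:=T^2/\ell.
\]
By (\ref{sigma}), $\sigma$ is a homeomorphism from $(u,v)$ onto $\R$. Let $x_0:=\sigma^{-1}(0)$ and $J:=(\gamma x_0,x_0)$. Lemma \ref{basic} gives
\[
\omega\bigl(J\times(v,u+1)\bigr)=\ell.
\]
On the set of points $q$ with $x(q)\in(u,v)$ we consider the function
\[
H:=\frac{\bar T\,\theta_b+T\,\theta_{\bar b}}{\ell}=\theta_b+\frac{T}{\ell}\,\sigma.
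\]
It grows at unit speed along the flow, and it is $\gamma$-invariant by (\ref{leaves}). For an open interval $Y\subset(v,u+1)$ define
\[
W(Y):=\{q\in\wM\mid \pi(q)\in J\times Y,\ |H(q)|<\tau/2\}.
\]
This set has volume $\tau\,\omega(J\times Y)$. Consequently,
\begin{equation}\label{goal}
\mbox{if $W(Y)$ projects injectively to $M$, then }\quad \vol(M,\alpha)\geq \frac{\omega(J\times Y)}{\ell}\,T^2.
\end{equation}

\begin{lem}\label{nested}
If $u<gu<gv<v$, then $H(q)-H(g^{-1}q)\geq\tau$ whenever $x(q)\in(gu,gv)$.
\end{lem}

\begin{proof}
On $(gu,gv)$ consider $F_1:=F_{b,gb}$ and $F_2:=F_{\bar b,g\bar b}$. With $x=x(q)$ we have
\[
H(q)-H(g^{-1}q)=\frac{\bar T F_1(x)+TF_2(x)}{\ell}.
\]
By Lemma \ref{basic}(ii), $F_1$ is strictly increasing and $F_2$ is strictly decreasing.

For every $j\in\Z$, the element $g\gamma^j$ maps $[u,v]$ onto $[gu,gv]$. So it has an attracting fixed point $w_j\in(gu,gv)$, and $T_j:=\per(g\gamma^j,w_j)\geq T$. We compute $T_j$ by Lemma \ref{basic}(i), once with $b$ and once with $\bar b$. In view of (\ref{leaves}),
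\[
F_1(w_j)+jT=T_j=F_2(w_j)-j\bar T.
\]
Thus the strictly increasing function $F_1-F_2$ has the value $-j\ell$ at $w_j$. It follows that $w_{j+1}\leq x\leq w_j$ for some $j$. Then
\[
F_1(x)\geq T_{j+1}-(j+1)T\geq -jT,\qquad F_2(x)\geq T_j+j\bar T\geq T+j\bar T.
\]
Hence $\bar TF_1(x)+TF_2(x)\geq T^2$.
\end{proof}

\begin{lem}\label{cross}
If $W(Y)$ does not project injectively to $M$, then there are $g\in\Gamma$ and $q\in\wM$ with
\begin{equation}\label{crossing}
q\in W(Y),\qquad g^{-1}q\in W(Y),\qquad u<gu<v<gv.
\end{equation}
\end{lem}

\begin{proof}
Take $g\neq1$ and $q$ with $q,g^{-1}q\in W(Y)$. The intervals $(u,v)$ and $(gu,gv)$ both contain $x(q)$. Since $J$ is disjoint from its translates by non-zero powers of $\gamma$, the element $g$ is not such a power. So $gu\neq u$ and $gv\neq v$. Lemma \ref{nested}, applied to $(g,q)$ and to $(g^{-1},g^{-1}q)$, shows that the two intervals are not nested. The two remaining configurations are exchanged when $(g,q)$ is replaced by $(g^{-1},g^{-1}q)$.
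\end{proof}

The element $\gamma$ moves the points of $(v,u+1)$ to the right. We call a set $J\times(y_0,\gamma y_0)$ with $y_0\in(v,u+1)$ a {\em cell}.

\begin{lem}\label{cell}
For every $y_0\in(v,u+1)$, the set $W((y_0,\gamma y_0))$ projects injectively to $M$.
\end{lem}

\begin{proof}
Otherwise take $g,q$ as in (\ref{crossing}) and put $(x,y)=\pi(q)$. Both $(x,y)$ and $(g^{-1}x,g^{-1}y)$ lie in the cell, so
\[
\gamma x<\gamma x_0<g^{-1}x,\qquad \gamma g^{-1}y>\gamma y_0>y.
\]
The element $g\gamma$ moves $u$ to the right and $x$ to the left. It therefore has an attracting fixed point $w_+\in(u,x)$, and $w_+=g\gamma w_+>gu$. The element $\gamma g^{-1}$ moves $y-1$ to the right and sends $gu$ to $u<gu$. As $y-1<u$, it has an attracting fixed point $w_-\in(y-1,gu)$. Since $y>gv$, we have
\[
gv-1<w_-<w_+<v.
\]
The function $F:=F_{b,gb}$ is defined on $(gv-1,v)$, and it is strictly decreasing because $gv>v$. Lemma \ref{basic}(i) and (\ref{leaves}) give
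\begin{align*}
\per(g\gamma,w_+)&=F_{b,g\gamma b}(w_+)=T+F(w_+),\\
\per(\gamma g^{-1},w_-)&=F_{gb,\gamma b}(w_-)=T-F(w_-).
\end{align*}
The sum of these two numbers is less than $2T$. But each of them is at least $T_{\min}=T$, by (A3).
\end{proof}

\section{A Margulis lemma for flat charts}

Let $0<\delta\leq 1/100$. A {\em $\delta$-flat chart} consists of a rectangle $R$, increasing homeomorphisms $\xi$ and $\eta$ from its two sides onto $[-3,3]$, a $\Gamma$-invariant Radon measure $\nu$ on $\Or$, and a number $L>0$. We require that
\begin{equation}\label{flat}
\bigl|\nu(P)-|P|\bigr|\leq\delta,\qquad \omega(P)\leq L\,(|P|+\delta)
\end{equation}
for every rectangle $P\subset R$, where $|P|$ is the Lebesgue measure in the coordinates $(\xi,\eta)$.

Given a rectangle $P$ and a strong unstable leaf $e$ over its bottom side, put
\[
B(P,e):=\{q\in\pi^{-1}(P)\mid |\theta_e(q)|\leq L\}.
\]
Then $gB(P,e)=B(gP,ge)$. Let $m$ be the $\Gamma$-invariant measure $\nu\otimes ds/(2L)$ on $\wM$, so that $m(B(P,e))=\nu(P)$. Let $R_0\subset R$ be the square $[-1,1]^2$, fix a leaf $e_0$ over its bottom side, and set
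\[
B:=B(R_0,e_0),\qquad d(g):=m(gB\,\triangle\,B).
\]
The function $d$ is symmetric and subadditive on $\Gamma$.

If $gR_0\subset R$, we attach to $g$ a vector $\kappa(g)\in\R^5$. Its first four entries are the coordinates of the four sides of $gR_0$ minus those of the corresponding sides of $R_0$. Its last entry is $F_{e_0,ge_0}(\xi^{-1}(0))/L$. We use the maximum norm on $\R^5$.

\begin{lem}\label{margulis}
There are universal constants $C_1\geq 1$, $\delta_0>0$ and $\rho_0\in(0,1/4]$ such that the following statements hold in every $\delta$-flat chart.

{\rm (i)} If $gR_0$ and $g'R_0$ lie in $R$, then $d(g^{-1}g')\leq C_1(\|\kappa(g)-\kappa(g')\|+\delta)$. In particular, $d(g)\leq C_1(\|\kappa(g)\|+\delta)$.

{\rm (ii)} If $\delta\leq\delta_0$, the elements with $d(g)\leq\rho_0$ generate a virtually nilpotent group.
\end{lem}

\begin{proof}
(i) Put $\epsilon=\|\kappa(g)-\kappa(g')\|$. The set $gR_0\,\triangle\,g'R_0$ is covered by four strips in $R$ of width at most $\epsilon$, so its $\nu$-measure is $O(\epsilon+\delta)$. Over $gR_0\cap g'R_0$, the functions $\theta_{ge_0}$ and $\theta_{g'e_0}$ differ by $F_{ge_0,g'e_0}$. This function has absolute value at most $L\epsilon$ at $\xi^{-1}(0)$. By Lemma \ref{basic}(ii) and (\ref{flat}), its absolute value is at most $L(7\epsilon+\delta)$ on the whole side of $R$. Hence $m(gB\,\triangle\,g'B)=O(\epsilon+\delta)$.

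(ii) We first check that $d(g)\leq1/2$ implies $gR_0\subset R$ and $\|\kappa(g)\|\leq 40$. We have $\nu(gR_0\,\triangle\,R_0)\leq 1/2$, so both sides of the rectangle $gR_0\cap R_0$ have length at least $1.7$. If $gR_0$ were not contained in $R$, it would contain a rectangle of Lebesgue measure at least $3.4$ inside $R$ and outside the interior of $R_0$. This contradicts (\ref{flat}). Moreover, $gB$ meets $B$, so $|F_{e_0,ge_0}|\leq 2L$ at some point of the side of $R$. This function varies there by at most $\omega(R)\leq 37L$. The claim follows.

The set $A:=\{g\mid d(g)\leq1/4\}$ is symmetric and contains $1$. It is finite because $B$ is compact. Let $\delta_0:=\min\{1/100,1/(8C_1)\}$ and divide $[-40,40]^5$ into cubes of side at most $1/(8C_1)$. If $g,g'\in A\cdot A$ have their vectors $\kappa$ in the same cube, then $g'\in gA$ by (i). So $A\cdot A$ is covered by a bounded number of left translates of $A$ by elements of $A\cdot A$. In other words, $A$ is a $K$-approximate group for a universal $K$.

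By \cite[Theorem 1.6]{bgt12}, a finite $K$-approximate group is covered by $N_0$ left cosets of a virtually nilpotent subgroup $G_0$, where $N_0$ depends only on $K$. Put $\rho_0:=1/(4N_0)$ and $S:=\{g\mid d(g)\leq\rho_0\}$. Then $S^{N_0}\subset A$, so the increasing sequence of sets $S^jG_0\subset\Gamma/G_0$ is stationary from $j=N_0$ on. Thus $\langle S\rangle\cap G_0$ has finite index in $\langle S\rangle$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We use the notation of Section \ref{collar}. Let $n\geq4$ be a large integer, to be fixed independently of $(M,\alpha)$. If some cell has area larger than $\ell/n^2$, then Lemma \ref{cell} and (\ref{goal}) give $T^2\leq n^2\,\vol(M,\alpha)$. We may therefore assume that all cells have area at most $\ell/n^2$.

\medskip

\noindent{\em Step 1. A flat chart.} Put $L:=n\ell/8$ and $\nu:=\omega/L$, and introduce the coordinates
\[
\xi(x):=\frac{\sigma(x)}{n\ell}\in\R,\qquad \eta(y):=\frac{8}{\ell}\,\omega\bigl(J\times[v,y]\bigr)-4\in[-4,4]
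\]
on $(u,v)$ and on $[v,u+1]$. By (\ref{sigma}) and the assumption on cells,
\begin{equation}\label{gammasmall}
\xi(\gamma x)=\xi(x)-1/n,\qquad 0\leq\eta(\gamma y)-\eta(y)\leq 8/n^2.
\end{equation}
For an interval $Y\subset[v,u+1]$ and $|i|\leq 4n+1$, the invariance of $\omega$ gives
\[
\nu(\gamma^iJ\times Y)=\nu(J\times\gamma^{-i}Y)=\frac1n\,|\eta(\gamma^{-i}Y)|=\frac1n\Bigl(|\eta(Y)|+O(1/n)\Bigr).
\]
Each $\gamma^iJ$ has $\xi$-length $1/n$. Summing over $i$, and allowing for two incomplete strips, we find
\begin{equation}\label{product}
\nu(P)=|P|+O(1/n)\qquad\mbox{for all rectangles }P\subset\{|\xi|\leq4\}\times[v,u+1].
\end{equation}
In particular, the square $R=\{|\xi|\leq3,\ |\eta|\leq3\}$ is an $O(1/n)$-flat chart.

We have $d(\gamma)=O(1/n)$. Indeed, (\ref{gammasmall}) bounds the first four entries of $\kappa(\gamma)$. For the last one, Lemma \ref{basic}(ii) gives
\[
|F_{e_0,\gamma e_0}(x_0)|=\bigl|F_{e_0,b}(x_0)+T-F_{e_0,b}(\gamma^{-1}x_0)\bigr|\leq 2\ell=16L/n.
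\]

\medskip

\noindent{\em Step 2. A crossing return to the central band is close to the identity.} Let $Y:=\{|\eta|<1/n\}$. Suppose that $g$ and $q$ satisfy (\ref{crossing}), and put $(x,y)=\pi(q)$. We claim that $d(g)=O(1/n)$.

Consider the coordinates $\xi':=\xi\circ g^{-1}$ and $\eta':=\eta\circ g^{-1}$, which satisfy the analogue of (\ref{product}). Both $\xi$ and $\xi'$ are defined on $(gu,v)$, and both $\eta$ and $\eta'$ are defined on $[gv,u+1]$. The numbers $\xi(x)$, $\xi'(x)$, $\eta(y)$ and $\eta'(y)$ are $O(1/n)$.

Let $x'\in(gu,v)$ satisfy $|\xi(x')|\leq4$ and $|\xi'(x')|\leq 4$, and let $X$ be the interval between $x$ and $x'$. We compute areas in both coordinate systems. Since $\eta'(gv)=-4\leq\eta(gv)$, the rectangle $X\times[gv,y]$ yields
\[
|\xi'(x')|\leq|\xi(x')|+O(1/n).
\]
Since $\eta(u+1)=4\geq\eta'(u+1)$, the rectangle $X\times[y,u+1]$ yields the same inequality with $\xi$ and $\xi'$ exchanged. Both functions are increasing and nearly vanish at $x$, so $\xi'(x')=\xi(x')+O(1/n)$.

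Now $\xi'\to-\infty$ at $gu$ and $\xi\to+\infty$ at $v$. Move $x'$ away from $x$ in either direction, until one of $|\xi|$ and $|\xi'|$ reaches $4$. For large $n$ the other one then exceeds $3$. So the estimate $\xi'=\xi+O(1/n)$ holds on all of $\{|\xi|\leq3\}\cup\{|\xi'|\leq3\}$.

Next take $x'$ with $\xi(x')=1$. Comparing the areas of the rectangles with one side $X$ and a vertex at $(x,y)$, we obtain $\eta'=\eta+O(1/n)$ on $[gv,u+1]$. In particular $\eta'(u+1)=4-O(1/n)$, so this interval contains $\{|\eta'|\leq 1\}$. The rectangle $gR_0$ is the square $[-1,1]^2$ of the coordinates $(\xi',\eta')$. Hence it lies in $R$, and the first four entries of $\kappa(g)$ are $O(1/n)$.

It remains to bound the last entry. Both $x$ and $g^{-1}x$ belong to $J$, and
\[
H(q)-H(g^{-1}q)=F_{b,gb}(x)+\frac T\ell\bigl(\sigma(x)-\sigma(g^{-1}x)\bigr).
\]
Thus $|F_{b,gb}(x)|\leq\tau+T\leq2\ell$. By Lemma \ref{basic}(ii),
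\[
|F_{e_0,ge_0}(x)|=\bigl|F_{e_0,b}(x)+F_{b,gb}(x)-F_{e_0,b}(g^{-1}x)\bigr|\leq3\ell,
\]
and replacing $x$ by $x_0$ changes $F_{e_0,ge_0}$ by at most $\ell$. So the last entry of $\kappa(g)$ has absolute value at most $4\ell/L=32/n$. Lemma \ref{margulis}(i) proves the claim.

\medskip

\noindent{\em Step 3. Conclusion.} Fix $n$ so large that the chart is $\delta_0$-flat and the bounds for $d(\gamma)$ and $d(g)$ are at most $\rho_0$. If $g,q$ as in Step 2 existed, then $\gamma$ and $g$ would generate a virtually nilpotent group, by Lemma \ref{margulis}(ii). By Lemma \ref{nil}, $gu$ would be a fixed point of $\gamma$. This is impossible because $u<gu<v$.

By Lemma \ref{cross}, $W(Y)$ projects injectively to $M$. Since $\omega(J\times Y)=\ell/(4n)$, we deduce from (\ref{goal}) that $T^2\leq 4n\,\vol(M,\alpha)$. In both cases $T^2\leq n^2\,\vol(M,\alpha)$. \qed

\section{Rectangles at the scale of the entropy}

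For the rest of the paper we rescale $\alpha$ so that $h_{\rm top}=1$. This does not change $h_{\rm top}^2\,\vol$.

An Anosov Reeb flow on a connected manifold is mixing, so we can use the measures constructed by Margulis \cite{mar70}; see also \cite{fiha19}. Each strong unstable leaf $e$ carries a measure $m_e$ which is locally finite, has no atoms and has full support. This family is $\Gamma$-equivariant. Regarded as measures in the variable $x$, its members satisfy
\[
dm_{e'}=\exp(F_{e,e'})\,dm_e.
\]
The strong stable leaves carry measures with the corresponding properties for the reversed flow. By the compactness of $M$, every half-leaf has infinite measure.

For $p\in\wM$, let $e(p)$ be the strong unstable leaf of $p$ and put $\theta_p:=\theta_{e(p)}$. Let $X_p(x)$ be the signed measure of the arc of $e(p)$ which goes from $p$ to the point over the line $x$. Define $Y_p(y)$ in the same way, using the strong stable leaf of $p$. These functions are increasing homeomorphisms onto $\R$ and depend continuously on $p$.

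Suppose that a rectangle $R$ contains $\pi(p)$ and $\pi(q)$. The logarithm of $dX_q/dX_p$ equals $\theta_p(q)$ at $x(q)$, and that of $dY_q/dY_p$ equals $-\theta_p(q)$ at $y(p)$. By Lemma \ref{basic}(ii) and its stable counterpart, on the sides of $R$ we have
\begin{equation}\label{dist}
\Bigl|\log\frac{dX_q}{dX_p}-\theta_p(q)\Bigr|\leq\omega(R),\qquad \Bigl|\log\frac{dY_q}{dY_p}+\theta_p(q)\Bigr|\leq\omega(R).
\end{equation}
The local products of these measures define the Bowen--Margulis measure. Its lift to $\wM$ is $\nu_0\otimes ds$, where $\nu_0$ is a $\Gamma$-invariant measure on $\Or$. By (\ref{dist}), the density of $\nu_0$ with respect to $dX_p\,dY_p$ lies between $e^{-2\omega(R)}$ and $e^{2\omega(R)}$ on $R$.

\begin{lem}\label{radius}
For every $\delta>0$ and $p\in\wM$ there is a unique $r(p)>0$ such that
\[
R(p):=\{|X_p|\leq r(p)\}\times\{|Y_p|\leq r(p)\}
\]
is a rectangle with $\omega(R(p))=\delta$. The function $r$ is continuous and $\Gamma$-invariant.
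\end{lem}

\begin{proof}
The product $\{|X_p|\leq r\}\times\{|Y_p|\leq r\}$ lies in $\Or$ for small $r$ but not for large $r$. As long as it does, its area is continuous in $(p,r)$ and strictly increasing in $r$. It is enough to show that the area tends to infinity as $r$ approaches the first value $r_*$ for which a corner $(x_1,y_1)$ reaches $\partial\Or$.

Let $q\in e(p)$ lie over $(x_1,y(p))$. As $y$ moves from $y(p)$ to $y_1$, it runs through a whole half-leaf of $q$. So $|Y_q(y)|\to\infty$, while $|Y_p(y)|\leq r_*$. By (\ref{dist}), the area of the rectangle with opposite corners $\pi(p)$ and $(x_1,y)$ tends to infinity.
\end{proof}

Fix a small $\delta\in(0,10^{-4})$, whose value will be specified in the next lemma. Equip $R(p)$ with
\[
\xi=\frac{3X_p}{r(p)},\qquad \eta=\frac{3Y_p}{r(p)},\qquad \nu=\frac{9\nu_0}{r(p)^2},\qquad L=1.
\]
This is a $100\delta$-flat chart. For $e_0$ we take the leaf which meets the strong stable leaf of $p$. Denote the resulting function $d$ by $d_p$. For each $g$, the number $d_p(g)$ depends continuously on $p$, and $d_{kp}(kgk^{-1})=d_p(g)$ for all $k\in\Gamma$.

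\begin{lem}\label{thin}
There are universal constants $\delta\leq\delta_0/100$ and $c_0>0$ with the following property. If $\vol(M,\alpha)<c_0$, then for every $p\in\wM$ there is $g\neq1$ with $d_p(g)<\rho_0$.
\end{lem}

\begin{proof}
The set $V:=\{q\in\pi^{-1}(R(p))\mid|\theta_p(q)|\leq\delta\}$ has volume $2\delta^2$. Put $K:=\lceil6/\delta\rceil^2$ and $c_0:=2\delta^2/K$. Then some $\Gamma$-orbit meets $V$ in more than $K$ points. Two of them, $q$ and $gq$ with $g\neq1$, have coordinates $(\xi,\eta)$ which differ by at most $\delta$.

By (\ref{dist}), on the horizontal side of $R(p)$ we have
\[
\frac{3X_q}{r(p)}=\xi-\xi(x(q))+O(\delta),\qquad \frac{3X_{gq}}{r(p)}=\xi-\xi(x(gq))+O(\delta).
\]
Since $X_{gq}\circ g=X_q$, it follows that $\xi(gx)=\xi(x)+O(\delta)$ whenever $|\xi(x)|\leq1$. The same argument applies to $\eta$. So $gR_0\subset R(p)$, and the first four entries of $\kappa(g)$ are $O(\delta)$.

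By Lemma \ref{basic}(ii), $|\theta_{e_0}|\leq2\delta$ on $V$. Hence
\[
|F_{e_0,ge_0}(x(gq))|=|\theta_{e_0}(gq)-\theta_{e_0}(q)|\leq4\delta,
\]
and the last entry of $\kappa(g)$ has absolute value at most $5\delta$. By Lemma \ref{margulis}(i), $d_p(g)=O(\delta)$. This is less than $\rho_0$ if $\delta$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We bound the volume from below first by a constant and then by a multiple of $\|M\|$.

\medskip

\noindent{\bf The uniform bound.} Let $\rot(g)$ be the translation number of $g$ on $\R$, and put
\[
\mathcal S:=\{g\neq1\mid|\rot(g)|<1/2\}.
\]
An element which preserves the fixed set of a hyperbolic element shifts it by some number $j$ of places, and so has translation number $j/2$. If it belongs to $\mathcal S$, it must fix that set pointwise. Recall also H\"older's theorem: a group acting freely on $\R$ is abelian. These facts have three consequences.

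\begin{enumerate}
\item[(a)] {\em A virtually nilpotent group generated by elements of $\mathcal S$ is abelian.} If it contains a hyperbolic element, then by Lemma \ref{nil} all generators fix a common point, and the group is cyclic. Otherwise it acts freely.
\item[(b)] {\em Commutation is an equivalence relation on $\mathcal S$.} If $g\in\mathcal S$ is hyperbolic, the elements of $\mathcal S$ which commute with it lie in a cyclic stabilizer. If $g$ is not hyperbolic, its centralizer contains no hyperbolic element, so it acts freely and is abelian.
\item[(c)] {\em No equivalence class is invariant under conjugation by $\Gamma$.} Suppose that $g\in\mathcal S$ commutes with all its conjugates. If $g$ is hyperbolic, then $\Gamma$ preserves $\Fix(g)$. All hyperbolic elements then have this fixed set, which contradicts (A3). If $g$ is not hyperbolic, each $kgk^{-1}g^{-1}$ lies in the centralizer of $g$ and has translation number zero. So it has a fixed point and is trivial. Then $g$ is central, whereas its centralizer acts freely.
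\end{enumerate}

Assume that $\vol(M,\alpha)<c_0$. By Lemma \ref{thin}, the set $S_p:=\{g\neq1\mid d_p(g)<\rho_0\}$ is non-empty for every $p$. If $g\in S_p$, then $d_p(g^4)\leq 1$, so $g^4R_0$ meets $R_0$. The sides of a rectangle have length less than $1$, so $g^4$ moves some point of $\R$ by less than $1$. Thus $|\rot(g^4)|<2$, that is, $g\in\mathcal S$.

By Lemma \ref{margulis}(ii) and (a), $S_p$ is contained in a single equivalence class. Each element of $S_p$ belongs to $S_{p'}$ for $p'$ near $p$, so this class is locally constant on $\wM$, and hence constant. Since $S_{kp}=kS_pk^{-1}$, it is invariant under conjugation. This contradicts (c). Therefore $\vol(M,\alpha)\geq c_0$.

\medskip

\noindent{\bf The bound by the simplicial volume.} Consider the connected open sets
\[
U(p):=\{q\in\wM\mid\pi(q)\in\mathrm{int}\,R(p),\ |\theta_p(q)|<1\}.
\]
Each has volume $2\delta$. Put $\Lambda:=e^2$. If $q\in U(p)$, then by (\ref{dist}) the coordinates $X_q,Y_q$ are $\Lambda$-bi-Lipschitz to $X_p,Y_p$ on the sides of $R(p)$.

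As in \cite{sau16}, we avoid collapsed regions by passing to a finite cover. The elements $g\neq1$ such that $gU(p)$ meets $U(p)$ for some $p$ fall into finitely many conjugacy classes. The group $\Gamma$ is residually finite, by \cite{hem87} and geometrization. So there is a normal subgroup $\Gamma'$ of finite index $D$ which contains none of them.

Choose $p_1,p_2,\dots$ successively, so that $p_j$ maximizes $r$ on the complement of $\Gamma'U(p_1)\cup\dots\cup\Gamma'U(p_{j-1})$. These points are uniformly separated in the compact manifold $\wM/\Gamma'$, so the process stops after some number $N$ of steps. Let $\mathcal P:=\Gamma'\{p_1,\dots,p_N\}$, and write $p\preceq p'$ if $p\in\Gamma'p_i$ and $p'\in\Gamma'p_j$ with $i\leq j$. The sets $U(p)$ with $p\in\mathcal P$ cover $\wM$, and
\begin{equation}\label{greedy}
p\preceq p',\ p\neq p'\quad\Longrightarrow\quad r(p)\geq r(p')\ \mbox{ and }\ p'\notin U(p).
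\end{equation}

\medskip

\noindent{\em Claim 1. Each $q\in\wM$ lies in $U(p)$ for a bounded number of $p\in\mathcal P$.}

\medskip

For such a $p$, write $X(p)=X_q(x(p))$ and $Y(p)=Y_q(y(p))$. Their absolute values are at most $\Lambda r(p)$. Sort these points into $80$ classes, according to the signs of $X(p)$ and $Y(p)$ and to the position of $\theta_p(q)$ in a partition of $(-1,1)$ into $20$ equal intervals. Let $p\preceq p'$ be distinct members of one class. We show that
\begin{equation}\label{sep}
|X(p')|\geq|X(p)|+r(p)/\Lambda\qquad\mbox{or}\qquad|Y(p')|\geq|Y(p)|+r(p)/\Lambda.
\end{equation}
If not, $\pi(p')$ lies in the interior of $R(p)$. The function $F_{e(p),e(p')}$ takes the value $\theta_p(q)-\theta_{p'}(q)$ at $x(q)$ and the value $\theta_p(p')$ at $x(p')$. Lemma \ref{basic}(ii) then gives $|\theta_p(p')|\leq1/10+\delta<1$. So $p'\in U(p)$, contradicting (\ref{greedy}).

Let $p_*$ be a first member of the class. By (\ref{sep}), all members satisfy $r(p)\geq r(p_*)/\Lambda^2$. Using (\ref{sep}) again, the points $(|X(p)|,|Y(p)|)$ are $r(p_*)/\Lambda^3$-separated, and they lie in a square of side $\Lambda r(p_*)$. This proves Claim 1.

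\medskip

\noindent{\em Claim 2. For each $p\in\mathcal P$, the number of $p'\preceq p$ such that $U(p')$ meets $U(p)$ is bounded.}

\medskip

Place a grid of boundedly many points on $R(p)$, of mesh less than $r(p)/\Lambda^2$ in the coordinates $X_p,Y_p$, whose outer rows and columns lie on the boundary. Let $q\in U(p)\cap U(p')$. Each open side of $R(p')$ either contains an endpoint of the corresponding side of $R(p)$ or is contained in that side. In the second case its length is at least $2r(p')/\Lambda^2\geq2r(p)/\Lambda^2$. So the interior of $R(p')$ contains a grid point $z$.

We have $|\theta_p-\theta_{p'}|<2$ at $q$. By Lemma \ref{basic}(ii), $|\theta_p-\theta_{p'}|<2+2\delta$ over $z$, since the rectangle which enters the comparison lies in $R(p)\cup R(p')$. Hence $U(p')$ contains a point over $z$ at which $\theta_p$ is an integer in $[-4,4]$. There are boundedly many such points, so Claim 2 follows from Claim 1.

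\medskip

Each $U(p_j)$ embeds in $\wM/\Gamma'$, so Claim 1 gives $2\delta N=O(D\,\vol(M,\alpha))$. Let $\mathcal N$ be the nerve of the cover $\{U(p)\}_{p\in\mathcal P}$. It is connected and simply connected, because $\wM$ is and the sets $U(p)$ are connected. The torsion free group $\Gamma'$ acts on $\mathcal N$ with finite stabilizers, hence freely. By Claim 2, applied to a last vertex of each triangle, $\mathcal N/\Gamma'$ has $O(N)$ triangles. Collapsing a maximal tree, we obtain a presentation of $\Gamma'$ with $O(N)$ relators of length at most three.

The presentation length $\mathrm{pl}(G)$ of a group $G$ is the minimum of $\sum_i\max\{0,|w_i|-2\}$ over all finite presentations of $G$, where the $w_i$ are the relators. We have shown that
\[
\frac{\mathrm{pl}(\Gamma')}{[\Gamma:\Gamma']}=O\bigl(\vol(M,\alpha)\bigr).
\]
Yoshida \cite{yos18} proved that the simplicial volume of a closed three-manifold is at most a universal constant times the infimum of the left-hand side over all subgroups of finite index. For hyperbolic $M$ this follows from Cooper's theorem \cite{coo99} that the hyperbolic volume is at most $\pi$ times the presentation length. Hence $\|M\|=O(\vol(M,\alpha))$. \qed

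\begin{thebibliography}{99}

\bibitem{aass23} A.~Abbondandolo, M.~R.~R.~Alves, M.~Sa\u{g}lam and F.~Schlenk, \emph{Entropy collapse versus entropy rigidity for Reeb and Finsler flows}, Selecta Math. \textbf{29} (2023); arXiv:2103.01144.

\bibitem{ab23} A.~Abbondandolo and G.~Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem{abhs18} A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. \textbf{211} (2018), 687--778.

\bibitem{abhs18b} A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere}, Compos. Math. \textbf{154} (2018).

\bibitem{abhs19} A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{Contact forms with large systolic ratio in dimension three}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{19} (2019), 1561--1582.

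\bibitem{abhs21} A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{Sharp systolic inequalities for Riemannian and Finsler spheres of revolution}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1815--1845.

\bibitem{apb14} J.~C.~\'Alvarez Paiva and F.~Balacheff, \emph{Contact geometry and isosystolic inequalities}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{apbt16} J.~C.~\'Alvarez Paiva, F.~Balacheff and K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. \textbf{301} (2016).

\bibitem{bar95} T.~Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems \textbf{15} (1995).

\bibitem{bar01} T.~Barbot, \emph{Plane affine geometry and Anosov flows}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{bm24} T.~Barthelm\'e and K.~Mann, with an appendix joint with J.~Bowden, \emph{Orbit equivalence of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, arXiv:2012.11811.

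\bibitem{bhs20} D.~Bechara Senior, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{On the relation between action and linking}, arXiv:2006.06266.

\bibitem{bgt12} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012).

\bibitem{coo99} D.~Cooper, \emph{The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem{cro88} C.~B.~Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. \textbf{27} (1988).

\bibitem{fen94} S.~R.~Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. \textbf{139} (1994).

\bibitem{fiha19} T.~Fisher and B.~Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem{fh13} P.~Foulon and B.~Hasselblatt, \emph{Contact Anosov flows on hyperbolic 3-manifolds}, Geom. Topol. \textbf{17} (2013).

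\bibitem{ghs26} H.~Geiges, J.~Hedicke and M.~Sa\u{g}lam, \emph{Bott-integrable contact forms with large systolic ratio}, arXiv:2604.19237.

\bibitem{gro82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982).

\bibitem{gro83} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem{heb82} J.~J.~Hebda, \emph{Some lower bounds for the area of surfaces}, Invent. Math. \textbf{65} (1982).

\bibitem{hem87} J.~Hempel, \emph{Residual finiteness for 3-manifolds}, in: Combinatorial group theory and topology, Ann. of Math. Stud. \textbf{111}, Princeton University Press, 1987.

\bibitem{kat82} A.~Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem{km18} S.~Kojima and G.~McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018).

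\bibitem{mar70} G.~A.~Margulis, \emph{Certain measures associated with U-flows on compact manifolds}, Funct. Anal. Appl. \textbf{4} (1970).

\bibitem{mar23} T.~Marty, \emph{Skewed Anosov flows in dimension 3 are Reeb-like}, preprint, 2023.

\bibitem{ota92} J.-P.~Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana \textbf{8} (1992).

\bibitem{sau16} R.~Sauer, \emph{Volume and homology growth of aspherical manifolds}, Geom. Topol. \textbf{20} (2016).

\bibitem{via} S.~Vialaret, \emph{Systolic inequalities for $S^1$-invariant contact forms in dimension three}, Trans. Amer. Math. Soc.

\bibitem{vit00} C.~Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{yos18} K.~Yoshida, \emph{Stable presentation length of 3-manifold groups}, Algebr. Geom. Topol. \textbf{18} (2018).

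\end{thebibliography}

\end{document}
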